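\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\one}{\mathbf 1}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Divisibility of motives]{Divisibility of motives in unequal characteristic\\ and the diagonal of singular fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If the generic fibre of a projective morphism of regular schemes is smooth with trivial Chow group of $0$-cycles, then every fibre of positive characteristic has a decomposition of the diagonal in the sense of Bloch, Esnault and Levine. This answers a question of Esnault. For schemes defined by equations of given degrees, the analogous property of higher level passes without loss from the very general complex member to all members, however singular. We also prove the Ax--Katz divisibility for the Frobenius eigenvalues of such schemes over $p$-adic fields.
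\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a smooth projective variety over a local field with residue field $\mathbb F_q$, and let $Y$ be the special fibre of a regular projective model. Esnault \cite{E} proved that $|Y(\mathbb F_q)|\equiv 1 \bmod q$ when the Chow group of $0$-cycles of $V$ is trivial. Fakhruddin and Rajan \cite{FR} had treated families over a finite field. In unequal characteristic, Berthelot, Esnault and R\"ulling \cite{BER} later weakened the hypothesis to $H^i(V,\sO_V)=0$ for $i>0$.

These theorems concern the cohomology of $Y$. For a singular variety, the statement about cycles which accounts for the congruence was found by Bloch, Esnault and Levine \cite{BEL}, who proved it for hypersurfaces of degree $\le N$ in $\PP^N$. Esnault asked in \cite[5.3]{E} whether it follows from the triviality of $0$-cycles on $V$, and named the moving of cycles over a discrete valuation ring as the obstacle. In \cite[5.4]{E} she asked about divisibility by higher powers $q^\kappa$. We answer the first question, and treat the second for schemes defined by equations of given degrees.

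We recall the condition of \cite{BEL}, allowing any level $\kappa\ge1$. Chow groups and motivic cohomology $H^i(-,j)$ have rational coefficients throughout. Let $k$ be algebraically closed of characteristic $p>0$, and let $Y\subset\PP^N_k$ be closed, with nonempty complement $U$. Let $\sigma:P\to\PP^N$ be an alteration such that $P$ is smooth projective and $Z=\sigma^{-1}(Y)_{\rm red}=\bigcup Z_i$ is a strict normal crossing divisor. The \emph{strata} are the connected components of the intersections $Z_I$, including $Z_\emptyset=P$. A closed subset $A\subset P$ is \emph{$\kappa$-good} if it meets every stratum in codimension $\ge\kappa$. The graph of $\sigma$ in $P\times U$ misses $Z\times U$, so it has a class
$$\Gamma_\sigma\in H^{2N}(P\times U,Z\times U;N).$$
We say that $Y$ has a \emph{decomposition of level $\kappa$} if, for every such $\sigma$, the class $\Gamma_\sigma$ vanishes over $P\setminus A$ for some $\kappa$-good $A$. Over another field of characteristic $p$, we first pass to the algebraic closure. A $1$-good set is contained in a $1$-good divisor, so level $1$ is condition (5.1) of \cite{E}.

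Let $V\subset \PP^N_F$ be smooth of dimension $n$, with hyperplane class $\xi$. We consider the condition
$$(C_\kappa)\qquad CH_i(V_{F'})=\Q\cdot\xi^{n-i}\ \text{ for all } i<\kappa \text{ and all field extensions } F'/F.$$
It suffices to test it over one algebraically closed field of infinite transcendence degree over a field of definition. Condition $(C_1)$ is the hypothesis of \cite[Cor.~1.2]{E}.

\begin{thm}\label{main}
Let $S$ be a connected regular scheme, separated and of finite type over a field or an excellent Dedekind ring. Let $X\subset\PP^N_S$ be a connected regular closed subscheme whose generic fibre is nonempty, smooth, and satisfies $(C_1)$. Then every fibre of $X\to S$ of positive characteristic has a decomposition of level $1$, in any projective embedding.
\end{thm}

No flatness is assumed, and the fibres may be reducible or nonreduced.

\begin{cor}\label{cor1}
The following schemes of positive characteristic have a decomposition of level $1$:
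\begin{itemize}
\item[i)] the special fibre of a regular projective model of a smooth, rationally chain connected variety over a local field;
\item[ii)] the special fibre of a regular projective model of a smooth, geometrically connected surface $V$ over a $p$-adic field with $H^1(V,\sO_V)=H^2(V,\sO_V)=0$;
\item[iii)] any $Y\subsetneq\PP^N$ defined by forms of degrees $d_1,\dots,d_r$ with $\sum d_i\le N$.
\end{itemize}
\end{cor}

Part ii) refines \cite[Th.~1.3]{E} and applies to Mumford's fake plane. It uses Bloch's conjecture for surfaces with $p_g=0$, proved in the preprint \cite{OAI}. Nothing else here depends on that preprint.

Theorem \ref{main} has no analogue in level $2$, since one may blow up closed points of the model. The situation is better for the universal family of equations. Fix $N>r\ge1$ and degrees $d_1,\dots,d_r\ge1$, and set $n=N-r$. A \emph{scheme of type $(d)$} is the zero scheme in $\PP^N$ of $r$ forms of these degrees, with no condition on its dimension or singularities. In Theorems \ref{higher} and \ref{adic} we assume that the smooth complete intersections of type $(d)$ have $H^n_{\rm prim}\ne0$. This excludes only linear spaces and quadrics of odd dimension.

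\begin{thm}\label{higher}
Let $V$ be the complex complete intersection of type $(d)$ with algebraically independent coefficients, and let $1\le\kappa\le n+1$. If $CH_i(V)=\Q$ for $i<\kappa$, then every scheme $Y\subsetneq \PP^N$ of type $(d)$, over every field of positive characteristic, has a decomposition of level $\kappa$.
\end{thm}

\begin{cor}\label{cor2}
If $d_1\ge\dots\ge d_r\ge2$, $d_1\ge3$ and $\sum_i\binom{d_i+\kappa-1}{\kappa}\le N$, then every scheme $Y\subsetneq\PP^N$ of type $(d)$ in positive characteristic has a decomposition of level $\kappa$.
\end{cor}

The generalized Bloch conjecture predicts the hypothesis of Theorem \ref{higher} up to the Ax--Katz exponent
$$\mu=\max\Big(0,\Big\lceil \frac{N+1-\sum d_i}{\max d_i}\Big\rceil\Big).$$
So this conjecture for a single complex variety would give a proof by cycles of the Ax--Katz congruence for all schemes of type $(d)$. Its consequence over local fields can be proved unconditionally.

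\begin{thm}\label{adic}
Let $K$ be a finite extension of $\Q_p$ with residue field $\mathbb F_q$, let $\ell\neq p$, and let $Y\subset\PP^N_K$ be a scheme of type $(d)$. For every $i$, the eigenvalues of a lifting of the geometric Frobenius on $H^i_c((\PP^N\setminus Y)_{\bar K},\Q_\ell)$ are algebraic integers divisible by $q^\mu$.
\end{thm}

Over finite fields this divisibility is due to Esnault and Katz \cite{EK}. Our results fall short of the general problem of \cite[5.4]{E}: we do not show that the Hodge level of an arbitrary smooth projective variety forces divisibility in each degree of its $\ell$-adic cohomology.

The method is to separate specialization from moving. We say that a motive over a field is \emph{divisible by $\LL^\kappa$} if it lies in the thick subcategory generated by the motives with compact support $h_c(T\times\mathbb A^\kappa)$, for $T$ any variety. We specialize this property by running the argument of \cite[\S2]{E} with motives in place of $\ell$-adic cohomology. For higher $\kappa$ we add Voisin's observation \cite{V} that the fibre square of the universal complete intersection has very few cycles. It then remains to return from motives to cycles, and this takes place over a field.

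\begin{thm}\label{equiv}
Let $k$ be algebraically closed of characteristic $p>0$, and let $Y\subsetneq\PP^N_k$ be closed with complement $U$. The following are equivalent:
\begin{itemize}
\item[i)] $h_c(U)$ is divisible by $\LL^\kappa$;
\item[ii)] $Y$ has a decomposition of level $\kappa$;
\item[iii)] for one alteration $\sigma$, the class $\Gamma_\sigma$ vanishes outside a $\kappa$-good set.
\end{itemize}
\end{thm}

In characteristic $p$, a class in $H^{2m}(-,m)$ of a singular projective scheme comes from vector bundles, hence from a product of Grassmannians. There it can be moved by the group action. We reduce the relative groups to this case by a doubling construction, as in Levine's work \cite{L}. Bondarko and Sosnilo \cite{BS} have given a different criterion for i), in terms of Chow-weight homology.

\section{Motives with support in a regular scheme}

We use the categories $DM(S)$ of Beilinson motives of Cisinski and D\'eglise \cite{CD}. Schemes in this section are separated and of finite type over a field or an excellent Dedekind ring. We write $\LL=\one(-1)[-2]$ and $H^i(S,j)=\Hom(\one,\one(j)[i])$. For $g:T\to\Spec k$ we put $h(T)=g_*\one$ and $h_c(T)=g_!\one$. We need the following facts.

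\begin{itemize}
\item[(a)] These categories have the six operations, with base change, localization and continuity \cite[\S\S14--15]{CD}. In particular there is a Mayer--Vietoris sequence for closed coverings.
\item[(b)] Absolute purity holds: $i^!\one=\LL^c$ for a closed immersion $i$ of codimension $c$ between regular schemes \cite[14.4.1]{CD}. So a dominant projective morphism $g$ of connected regular schemes, with generic fibre of dimension $n$, satisfies $g^!\one=\LL^{-n}$ and has a trace $g_*\one\to\LL^n$. For $n=0$, its composite with $\one\to g_*\one$ is the degree of $g$.
\item[(c)] There are isomorphisms $KH_m(S)_\Q\cong\bigoplus_jH^{2j-m}(S,j)$, compatible with pullback (\cite{Ci}, \cite[\S14.1]{CD}). For $S$ regular, $H^i(S,j)=0$ if $i>2j$, and $H^{2j}(S,j)={\rm Gr}^j_\gamma K_0(S)_\Q$. On smooth varieties the groups $H^{2j}(-,j)$, with or without supports, are the Chow groups.
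\end{itemize}

Let $\sE^\kappa(S)\subset DM(S)$ be the thick subcategory generated by the objects $g_!\one\otimes\LL^\kappa$, for $g:T\to S$ separated of finite type. Its objects are said to be divisible by $\LL^\kappa$. These subcategories decrease with $\kappa$. They are stable under $g_!$ and, by base change, under arbitrary pullback. The objects of $\sE^0$ are the cohomological motives of Ayoub and Zucker \cite{AZ}, and the next lemma is a variant of their stability results.

For a closed subset $i:W\to X$ we write $\one_W^X=i_*i^!\one_X$.

\begin{lem}\label{support}
If $X$ is regular and $W\subset X$ is closed of codimension $\ge\kappa$, then $\one^X_W\in\sE^\kappa(X)$.
\end{lem}

\begin{proof}
We argue by induction on $\dim X$, and for fixed $X$ by noetherian induction on $W$. We may assume that $X$ is connected and $\emptyset\ne W\ne X$. Choose a nonempty connected regular open subscheme $W^\circ\subset W_{\rm red}$. Let $u:W^\circ\to X$ be the immersion and $c\ge\kappa$ its codimension. Localization and purity give a triangle
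$$\one^X_{W\setminus W^\circ}\to\one^X_W\to u_*\one\otimes\LL^c .$$
So it suffices to show that $u_*\one\in\sE^0(X)$.

By de Jong \cite[Cor.~5.15]{dJ}, the closure of $W^\circ$ has a projective alteration $W'$ which is regular. Let $\pi:W'\to X$ be the induced map, and let $j:\pi^{-1}(W^\circ)\to W'$ be the open immersion, with complement $D$. By (b), $u_*\one$ is a direct summand of $\pi_*j_*\one$. The object $j_*\one$ is the cone of $\one^{W'}_D\to\one$. It lies in $\sE^0(W')$ by induction, as $\dim W'<\dim X$. Since $\pi_*=\pi_!$, the lemma follows.
\end{proof}

Now let $S$ be connected and regular, with generic point $\eta$. Let $X\subset\PP^N_S$ be a connected regular closed subscheme, with structure map $f$ and smooth generic fibre $V$ of dimension $n$ and degree $\delta$. For $W\subset X$ closed, set $h_W=f_*\one^X_W$. By Lemma \ref{support},
\begin{equation}\label{hW}
h_W\in\sE^\kappa(S)\quad\text{if }\operatorname{codim}W\ge\kappa .
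\end{equation}
Put $\Pi=\PP^N_S\times_S\PP^N_S$ and $c=2N-n$. Adjunction, base change and (b) give
\begin{equation}\label{hom}
\Hom(f_*\one,h_W)=H^{2c}_{W\times_SX}(\Pi,c).
\end{equation}
Over $\eta$ this is the usual description of morphisms by $n$-cycles on $W_\eta\times V$.

For $0\le a\le n$, let $u_a:\LL^a\to f_*\one$ be given by $\xi^a$. Let $v_a:f_*\one\to\LL^a$ be multiplication by $\delta^{-1}\xi^{n-a}$ followed by the trace. Then $v_au_a\in H^0(S,0)=\Q$ equals $1$, as one sees at $\eta$.

\begin{prop}\label{spread}
Assume that $V$ satisfies $(C_\kappa)$, where $\kappa\le n+1$. Let $e$ be an idempotent endomorphism of $f_*\one$ with $v_ae=0$ for all $a<\kappa$. Then there are a closed subset $W\subset X$ of codimension $\ge\kappa$ and an endomorphism $\gamma$ of $f_*\one$ factoring through $h_W$, such that $e\gamma e$ and $e$ agree over $\eta$.
\end{prop}

\begin{proof}
We start from the iterated decomposition of the diagonal \cite{Pa}. In $CH_n(V\times V)$ one has
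\begin{equation}\label{diag}
\Delta=\sum_{a<\kappa}\alpha_a\times\xi^{n-a}+\Gamma,
\end{equation}
where $\alpha_a\in CH^a(V)$, and $\Gamma$ is supported on $W_\eta\times V$ with $W_\eta$ of codimension $\ge\kappa$. To see this, suppose that the remainder is supported over a subset of codimension $a<\kappa$. Over each generic point $w$ of codimension $a$ of that subset, it restricts to an $a$-cycle on $V_{k(w)}$. By $(C_\kappa)$ this is a multiple of $\xi^{n-a}$. After subtracting the corresponding multiples of $\overline{\{w\}}\times\xi^{n-a}$, the localization sequence moves the remainder over a subset of codimension $\geq a+1$.

The endomorphism $\alpha_a\times\xi^{n-a}$ factors through $v_a$. Hence \eqref{diag} gives $e=e\Gamma e$ over $\eta$.

Let $W$ be the closure of $W_\eta$. For any closed subset $C$ of the regular scheme $\Pi$ we have $H^{2c+1}_C(\Pi,c)=0$, by (b), (c) and a stratification of $C$. So restriction from $S$ to an open subset is surjective on the group \eqref{hom}. By continuity, so is restriction to $\eta$. Thus $\Gamma$ extends to a morphism $f_*\one\to h_W$, and we take for $\gamma$ its composite with $h_W\to f_*\one$.
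\end{proof}

\section{Moving relative classes in positive characteristic}

In this section we prove Theorem \ref{equiv}. The field $k$ is algebraically closed of characteristic $p>0$. We fix a smooth projective $P$ with a strict normal crossing divisor $Z$, and a connected smooth projective variety $T$. Set $m=\dim T+\kappa$.

Finite unions of $\kappa$-good sets are $\kappa$-good, so the limits over $\kappa$-good $A$ below are filtered. For $D\to P$ we write $D_A$ for the inverse image of $P\setminus A$. When $D$ is finite over $P$ we put
$$F^j(D)=\varinjlim_A H^{2m+j}(D_A\times T,m).$$

\begin{lem}\label{move}
For every scheme $D$ finite over $P$, one has $F^0(D)=0$.
\end{lem}

\begin{proof}
Let $\alpha\in H^{2m}(Q,m)$, where $Q=D_A\times T$. As $Q$ has characteristic $p$, the map $K_0(Q)_\Q\to KH_0(Q)_\Q$ is bijective, by Weibel's theorem in the form \cite[Th.~9.6]{TT}. By (c), $\alpha$ is therefore the image of an element of $K_0(Q)_\Q$.

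The scheme $Q$ is quasi-projective. So this element is a combination of vector bundles, each of which becomes globally generated after a twist by a very ample line bundle. It is thus pulled back along a morphism $\phi:Q\to G$, where $G$ is a product of Grassmannians. Taking components of weight $m$ gives $\alpha=\phi^*z$ with $z\in CH^m(G)$.

Represent $z$ by a cycle with support $C$. A product of general linear groups acts transitively on $G$, and trivially on its Chow groups. We apply the dimension statement of Kleiman's theorem \cite[Th.~2(i)]{K}, which holds in all characteristics. After a general translation of $C$, the part of $\phi^{-1}(C)$ lying over a stratum $\Sigma$ has dimension at most
$$\dim\Sigma+\dim T-m=\dim\Sigma-\kappa,$$
for each of the finitely many $\Sigma$.

The map $Q\to P\setminus A$ is proper. Hence the union $A'$ of $A$ and the image of $\phi^{-1}(C)$ is closed in $P$, and it is $\kappa$-good. Over $P\setminus A'$ the morphism $\phi$ factors through $G\setminus C$, where $z$ vanishes.
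\end{proof}

\begin{prop}\label{relative}
For every $j\ge0$,
$$\varinjlim_A H^{2m+j}(P_A\times T,Z_A\times T;m)=0.$$
\end{prop}

\begin{proof}
We first show that $F^j(D)=0$ for all $j\ge0$ when $D=Z_I\cap(Z_{i_1}\cup\dots\cup Z_{i_t})$. For $j=0$ this is Lemma \ref{move}. For $j>0$ and $t=1$ it follows from (c), since $D$ is smooth. For $t>1$ write $D=D'\cup D''$, where $D'=Z_I\cap Z_{i_1}$ and $D''$ is the union of the other terms. Both $D''$ and $D'\cap D''$ have the same form as $D$, with $t-1$ terms. So the exact sequence
$$F^{j-1}(D'\cap D'')\to F^j(D)\to F^j(D')\oplus F^j(D'')$$
gives the claim by induction on $t$.

For $j>0$, the group in the proposition lies in an exact sequence between $F^{j-1}(Z)$ and $F^j(P)$. Both vanish.

For $j=0$, let $D=\Spec_P(\sO_P\times_{\sO_Z}\sO_P)$. It is finite over $P$, and is the union of two copies $P_1,P_2$ of $P$ meeting along $Z$. By Mayer--Vietoris, the pair $(P_1,Z)$ has the same cohomology as $(D,P_2)$. The latter is a direct summand of the cohomology of $D$, because $D$ retracts onto $P_2$. All this holds over $P\setminus A$ and after taking the product with $T$. So our group is a direct summand of $F^0(D)$, which is zero.
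\end{proof}

\begin{proof}[Proof of Theorem \ref{equiv}]
Let $h(P_A,Z_A)$ be the fibre of $h(P_A)\to h(Z_A)$. Poincar\'e duality for $U$ gives
$$H^{2N}(P_A\times U,Z_A\times U;N)=\Hom(h_c(U),h(P_A,Z_A)).$$
The class $\Gamma_\sigma$ corresponds to $\sigma^*:h_c(U)\to h_c(P\setminus Z)=h(P,Z)$.

i) $\Rightarrow$ ii). Let $\mathcal H$ be the class of direct summands of the motives $h(T)\otimes\LL^\kappa$ with $T$ smooth projective. By alterations and localization, $\mathcal H$ generates $\sE^\kappa(k)$. By (c), $\Hom(H,H'[i])=0$ for $H,H'\in\mathcal H$ and $i>0$. Hence $\mathcal H$ is the heart of a bounded weight structure on $\sE^\kappa(k)$, by Bondarko \cite[4.3.2, 5.2.2]{B}. In particular there is a triangle
$$M_{\le0}\to h_c(U)\to M_{\ge1},$$
where $M_{\le0}$ is obtained by extensions and direct summands from the $H[-j]$ with $j\ge0$, and $M_{\ge1}$ likewise from the $H[i]$ with $i\ge1$. For $i\ge1$ we have
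$$\Hom(h_c(U),h(T)\otimes\LL^\kappa[i])=H^{2(N-\kappa)+i}(U\times T,N-\kappa)=0,$$
as $U\times T$ is smooth. So the second arrow vanishes, and $h_c(U)$ is a direct summand of $M_{\le0}$.

Consider the motives $M$ with $\varinjlim_A\Hom(M,h(P_A,Z_A))=0$. Their class is stable under extensions and direct summands. By duality for $T$, Proposition \ref{relative} says that it contains $h(T)\otimes\LL^\kappa[-j]$ for all $j\ge0$. It therefore contains $h_c(U)$, which proves ii).

ii) $\Rightarrow$ iii) holds because a suitable $\sigma$ exists, by de Jong.

iii) $\Rightarrow$ i). The morphism $\sigma^*$ factors through the fibre of $h(P,Z)\to h(P_A,Z_A)$. By Mayer--Vietoris, this fibre is an iterated extension of shifts of the motives of the strata $\Sigma$ with support in $A\cap\Sigma$. By Lemma \ref{support} it is divisible by $\LL^\kappa$. Finally $\sigma^*$ is split injective, by (b) applied to $P\setminus Z\to U$. So $h_c(U)$ is divisible by $\LL^\kappa$.
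\end{proof}

\section{The proofs of Theorems \ref{main}, \ref{higher}, \ref{adic} and their consequences}

\begin{proof}[Proof of Theorem \ref{main}]
Set $e=1-u_0v_0$, so that $f_*\one=\one\oplus M$ with $M$ the image of $e$. Proposition \ref{spread} with $\kappa=1$ provides $W$ and $\gamma$. By continuity, $e-e\gamma e$ vanishes on a nonempty open subset $S^\circ\subset S$. By localization it factors through $h_{W'}$, where $W'=f^{-1}(S\setminus S^\circ)$. As $X$ is irreducible and dominates $S$, the set $W'$ has codimension $\ge1$.

The identity of $M$ thus factors through $h_W\oplus h_{W'}$, and \eqref{hW} gives $M\in\sE^1(S)$. Let $Y$ be a geometric fibre. By proper base change, the cone of $\one\to h(Y)$ is divisible by $\LL$. For any embedding $Y\subset\PP^{N'}$ with complement $U$, the triangle
$$h_c(U)\to h(\PP^{N'})\to h(Y)$$
shows that $h_c(U)$ is divisible by $\LL$. We conclude by Theorem \ref{equiv}.
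\end{proof}

For the remaining proofs, let $B$ be the affine space over $\Z$ of $r$-tuples of forms of degrees $d_1,\dots,d_r$. Let $X\subset\PP^N_B$ be the universal zero scheme, with structure map $f$. It is a vector bundle over $\PP^N_\Z$, hence connected and regular. Every scheme of type $(d)$ over a field is a fibre of $f$ at a field-valued point.

\begin{proof}[Proof of Corollary \ref{cor1}]
Rational chain connectedness implies $(C_1)$, which gives i). For ii), descend $V$ to a finitely generated field and embed that field in $\C$. By \cite{OAI}, the Albanese map on $0$-cycles of degree zero is an isomorphism for a complex surface with $p_g=0$. The Albanese variety is trivial here, so $(C_1)$ holds. For iii), apply Theorem \ref{main} to $X\to B$. Its generic fibre is a smooth Fano variety or a point, hence rationally chain connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
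The generic fibre of $f$ satisfies $(C_\kappa)$, since $V$ is obtained from it by extending scalars to $\C$. As $K_0(B)=\Z$, we have $H^{2j}(B,j)=0$ for $j\ne0$. So $v_bu_a=0$ for $a\ne b$, and
\begin{equation}\label{split}
f_*\one=\one\oplus\LL\oplus\dots\oplus\LL^n\oplus M,
\end{equation}
where $M$ is the image of $e=1-\sum_{a=0}^n u_av_a$. Over the generic point, $M$ realizes the primitive cohomology, so it is not zero there.

We claim that $\End(M)=\Q$. By \eqref{hom},
$$\End(f_*\one)=H^{2c}_{X\times_BX}(\Pi,c),\qquad c=N+r.$$
The diagonal $X\subset X\times_BX$ is regular of codimension $c$ in $\Pi$. Two distinct points impose independent conditions on forms of positive degree. So the complement of the diagonal is a vector bundle over $(\PP^N\times\PP^N\setminus\Delta)_\Z$, of codimension $2r$ in $\Pi$. Localization, purity and homotopy invariance give an exact sequence
\begin{equation}\label{count}
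\Q\to\End(f_*\one)\to H^{2n}\big((\PP^N\times\PP^N\setminus\Delta)_\Z,n\big).
\end{equation}
The last group is a quotient of $H^{2n}((\PP^N\times\PP^N)_\Z,n)=\Q^{n+1}$. Thus $\dim\End(f_*\one)\le n+2$. Since \eqref{split} has $n+2$ nonzero summands, the claim follows.

Now take $W$ and $\gamma$ as in Proposition \ref{spread}. The endomorphism $e\gamma e$ of $M$ is a scalar, and this scalar is $1$ at the generic point. So $M$ is a direct summand of $h_W$ over the whole of $B$, and $M\in\sE^\kappa(B)$ by \eqref{hW}.

Let $Y$ be the fibre at a field-valued point $b$, with complement $U$. The restriction $h(\PP^N)\to h(Y)$ is the identity on $\one\oplus\dots\oplus\LL^n$. Hence there is a triangle
\begin{equation}\label{tri}
h_c(U)\to\LL^{n+1}\oplus\dots\oplus\LL^N\to b^*M.
\end{equation}
As $\kappa\le n+1$, the motive $h_c(U)$ is divisible by $\LL^\kappa$. We conclude by Theorem \ref{equiv}.
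\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Under these inequalities, Esnault, Levine and Viehweg \cite[Th.~4.6]{ELV} show that $CH_i(V)=\Q$ for $i<\kappa$. The inequalities also give $N\ge r(\kappa+1)$, so $\kappa\le n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{adic}]
Define the summand $\mathcal M$ of $Rf_*\Q_\ell$ on $B_K$ by the same projector $e$. On the open set $B^\circ$ over which $f$ is smooth, it equals $\mathcal P[-n]$, where $\mathcal P\neq0$ is the lisse sheaf of primitive cohomology.

The count \eqref{count} holds in $\ell$-adic cohomology over $\bar K$. Indeed $n<N$, so removing the diagonal does not change $H^{2n}(\PP^N\times\PP^N)$. Hence $\End(\mathcal M_{\bar K})=\Q_\ell$. By the decomposition theorem \cite[6.2.5]{BBD}, $\mathcal M_{\bar K}$ is a sum of shifted simple perverse sheaves, so it has just one summand. Thus $\mathcal M$ is, up to shift, the intermediate extension of $\mathcal P$.

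Following \cite{DE}, call a sheaf \emph{integral} if at each closed point the eigenvalues of a Frobenius lifting are algebraic integers. We check that $\mathcal P(\mu)$ is integral. Let $b\in B^\circ$ be a closed point, and let $q_b$ be the order of the residue field of $K(b)$. By Ochiai \cite[Th.~B, D]{O}, the alternating traces of the positive powers of a Frobenius lifting on the cohomology of $X_b$ are integers. They also agree with the traces on the Weil--Deligne representations attached to $p$-adic cohomology. Outside the primitive part, the cohomology is spanned by powers of $\xi$. So the characteristic polynomial on $\mathcal P_b$ is rational and equals its $p$-adic counterpart.

The Hodge filtration on $H^n_{\rm prim}$ has all its jumps $\ge\mu$, by Deligne \cite{D}. By weak admissibility, every root of this polynomial has $p$-adic valuation at least that of $q_b^\mu$. The roots are algebraic integers by \cite[Th.~1.5]{E}. Therefore they are divisible by $q_b^\mu$, as required.

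By Zheng \cite{Z}, the higher direct images $R^ig_*$ preserve integrality, for any morphism $g$ of separated schemes of finite type over $K$. The intermediate extension is obtained by successive direct images under open immersions and truncations \cite[2.1.11]{BBD}. So all cohomology sheaves of $\mathcal M(\mu)$ are integral. Since $\mu\le n+1$, the $\ell$-adic version of \eqref{tri} finishes the proof.
\end{proof}

\section{Comments}

\noindent 5.1. The divisibility of $h_c(U)$ obtained in the proofs of Theorems \ref{main} and \ref{higher} holds over the field of definition of the fibre, in any characteristic. Over $\mathbb F_q$, Deligne's integrality theorem turns divisibility by $\LL^\kappa$ into divisibility of all Frobenius eigenvalues on $H^*_c(U_{\bar{\mathbb F}_q},\Q_\ell)$ by $q^\kappa$. So one recovers the congruences of \cite[Cor.~1.2]{E} and, for smooth generic fibre, of \cite{FR}. Positive characteristic is used only in Lemma \ref{move}, to compare $K_0$ with $KH_0$.

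\medskip
\noindent 5.2. The two specialization arguments differ in one step. On a general regular model, the error $e-e\gamma e$ is supported over a proper closed subset of the base. This guarantees only one factor $\LL$, which agrees with the effect of a blow-up noted in \cite[5.1]{E}. On the universal family the error is zero, because $\End(M)=\Q$.

\medskip
\noindent 5.3. Two problems remain open. The hypothesis of Theorem \ref{higher} is not known up to $\kappa=\mu$, and the range of Corollary \ref{cor2} is in general much smaller. Also, the proof of Theorem \ref{adic} uses that a smooth complete intersection has primitive cohomology in a single degree. For an arbitrary variety with bad reduction, alternating traces do not separate the degrees. So our argument does not carry the Hodge level over to the individual $\ell$-adic cohomology groups.

\end{document}
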